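# The two-electron Dirac–Coulomb Hamiltonian: self-adjointness, the Breit–Pauli correction, and continuum dissolution

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the unprojected Dirac–Coulomb Hamiltonian of a helium-like ion with a point nucleus is essentially self-adjoint whenever $Z/c$ is below a universal constant. For large $c$, every discrete Schrödinger level gives rise to resonances whose shift is $c^{-2}$ times the Breit–Pauli correction. The resonance coming from the ground state has strictly positive width. This proves, in the nonrelativistic regime, the continuum dissolution predicted by Brown and Ravenhall in 1951.

## 1. Introduction

In atomic units, with the rest energy subtracted, the Dirac–Coulomb Hamiltonian on $L^2(\mathbb R^6;\mathbb C^4\otimes\mathbb C^4)$ is
$$H_c=cH_0+c^2(\beta_1+\beta_2-2)+W,$$
where
$$H_0=\alpha_1\cdot p_1+\alpha_2\cdot p_2,\qquad W=\frac1{|x_1-x_2|}-\frac Z{|x_1|}-\frac Z{|x_2|}.$$
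The Dirac–Fock functional is the expectation of this operator, or of its $N$-electron version, in Slater determinants. Meng [M] proved that the Dirac–Fock and Hartree–Fock ground-state energies differ by $O(c^{-2})$. For regular nuclear potentials he identified the leading difference as the Breit–Pauli term.

Much less is known about the operator that Dirac–Fock theory approximates. The symbol of $H_0$ is singular on the cone $|p_1|=|p_2|$, and the Coulomb potentials are not $H_0$-bounded. Brown and Ravenhall [BR] argued that the bound states should dissolve in the continuum. Quantum chemists accordingly compute them as resonances [PBK]. Dereziński [D] posed the basic spectral questions as open problems, starting with self-adjointness.

Okaji, Kalf and Yamada [OKY] announced essential self-adjointness and absence of eigenvalues, but Deckert and Oelker [DO] found a gap in the self-adjointness proof. The best established result that I know is that of [DO] (see also [O]): for a *bounded* external potential and interaction coupling below $2/\pi$, a distinguished self-adjoint extension exists.

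**Theorem 1.** *There is a universal $\nu_0>0$ such that*
$$K=H_0+\frac g{|x_1-x_2|}-\frac\nu{|x_1|}-\frac\nu{|x_2|}$$
*is essentially self-adjoint on $C_c^\infty(\mathbb R^6;\mathbb C^{16})$ for $0<g\le\nu_0$ and $|\nu|\le\nu_0$. In particular, $H_c$ is essentially self-adjoint if $Z\ge1$ and $Z/c\le\nu_0$.*

For the next two theorems fix $Z\ge1$, and let $H_c$ denote the closure restricted to antisymmetric functions. Let $H_\infty=\frac12(p_1^2+p_2^2)+W$ act on the antisymmetric functions with $\beta_1=\beta_2=1$. Let $E$ be a discrete eigenvalue of $H_\infty$, with eigenspace $\mathcal V$ of dimension $m$. Define a Hermitian operator $B$ on $\mathcal V$ by
$$\langle\psi',B\psi\rangle=\frac14\sum_j\langle\sigma_j\cdot p_j\psi',(W-E)\,\sigma_j\cdot p_j\psi\rangle+\frac14\langle p_1^2\psi',p_2^2\psi\rangle .$$
By the eigenvalue equation, this is the weak form of the sum of the mass-velocity, Darwin and spin-orbit terms,
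$$\sum_j\Big(-\tfrac18p_j^4+\tfrac18\Delta_jW+\tfrac14\sigma_j\cdot(\nabla_jW\times p_j)\Big).$$
Put $f_\theta=e^{3\theta}f(e^\theta\,\cdot)$. We call $f$ *analytic* if $\theta\mapsto f_\theta\in L^2$ extends analytically to $|\operatorname{Im}\theta|<\pi/4$.

**Theorem 2.** *There is $r>0$ such that, for large $c$ and all analytic $f,f'$, the function $\langle f',(H_c-\zeta)^{-1}f\rangle$ continues meromorphically from $\operatorname{Im}\zeta>0$ to $|\zeta-E|<r$. This disc contains exactly $m$ resonances (poles of these functions, counted with their algebraic multiplicity as eigenvalues of the complex-dilated operator). They satisfy*
$$\zeta_k(c)=E+c^{-2}b_k+o(c^{-2}),$$
*where $b_1,\dots,b_m$ are the eigenvalues of $B$. Moreover, for $\psi\in\mathcal V$ and $t\in\mathbb R$,*
$$\lim_{c\to\infty}e^{-ic^2t(H_c-E)}\psi=e^{-itB}\psi .$$

**Theorem 3.** *Suppose that no nonzero $\psi\in\mathcal V$ vanishes identically on $\{x_1=x_2\}$. Then for large $c$ we have $\operatorname{Im}\zeta_k(c)<0$ for every $k$, and the spectrum of $H_c$ in $(E-r,E+r)$ is purely absolutely continuous.*

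Theorem 3 applies to the ground state, which is a strictly positive continuous function times the spin singlet.

The constant $\nu_0$ and the thresholds for $c$ are not computed, so the value $c\approx137$ is not certified. The case of three or more electrons remains open.

**Method.** We decompose dyadically in the *total* momentum, which commutes with the repulsion. This reduces Theorem 1 to one resolvent estimate. Near $x_1=x_2$ the repulsion is not a small perturbation, however small $g$ is, so there we use its sign through two virial identities. Elsewhere we use positive commutators in the tradition of Morawetz and Lavine. Theorem 2 combines complex dilation [BC] with the kinetic balance ansatz also used in [M]. Theorem 3 comes from a singularity of the equation on the sphere $|x_1-x_2|=1/(2c^2)$, familiar to physicists from radial reductions of the two-body Dirac equation.

## 2. Preliminaries

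Inner products are antilinear in the first slot, $\langle y\rangle=(1+|y|^2)^{1/2}$, and $\|\cdot\|_s$ is the norm of $H^s(\mathbb R^6)$. Put
$$x=x_1-x_2,\quad X=\tfrac12(x_1+x_2),\quad p=\tfrac12(p_1-p_2),\quad P=p_1+p_2,\quad \xi=(p_1,p_2).$$
Then $H_0=h_0+Y$, where $h_0=(\alpha_1-\alpha_2)\cdot p$ and $Y=\frac12(\alpha_1+\alpha_2)\cdot P$. The matrix $h_0(p)$ has eigenvalues $0$ and $\pm2|p|$. Set $V=g/|x|$, $h=h_0+V$, and
$$D=\alpha_1\cdot p_1-\alpha_2\cdot p_2=D'+D'',\qquad D'=(\alpha_1+\alpha_2)\cdot p,\quad D''=\tfrac12(\alpha_1-\alpha_2)\cdot P.$$
The operator
$$Q:=DH_0=p_1^2-p_2^2=2P\cdot p$$
is scalar. For a symmetric operator $b$ and a real function $\phi$,
$$\begin{aligned}\langle u,i[Q,b]u\rangle&=-2\operatorname{Im}\langle Qu,bu\rangle,\\ 2i\operatorname{Im}\langle D\phi u,bu\rangle&=\langle u,(\phi[D,b]+[\phi,bD])u\rangle .\end{aligned}\tag{2.1}$$

For a weight $\mu(x_1,x_2)$, let $\Psi^k(\mu)$ be the class of pseudodifferential operators whose symbols satisfy $|\partial^\gamma_{x_1,x_2}\partial_\xi^{\gamma'}a|\le C_{\gamma\gamma'}\,\mu\,\langle\xi\rangle^{k-|\gamma'|}$. Write $\Psi^k=\Psi^k(1)$. We use the following standard facts.

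**(F1)** Under composition, orders add and weights multiply, and $\Psi^0$ is bounded on each $H^s$. If $A\in\Psi^k$ and $\phi$ is a scalar function whose derivatives of positive order are $O(\mu)$, then $[\phi,A]\in\Psi^{k-1}(\mu)$. An operator placed between cutoffs with separated supports has order $-\infty$. See [H, Ch. 18]. On functions with bounded $P$-support, $P$ is a convolution in $X$ with a Schwartz function, so it is bounded in all our weighted norms.

**(F2)** If $A\in\Psi^0$, then $A$ and $\nabla_x[A,|x|]$ are bounded on $L^2$ with the weights $|x|^{\pm1}$. Indeed, $\partial[A,|x|]=[\partial A,|x|]-(\partial|x|)A$. Both $A$ and the commutator of a $\Psi^1$ operator with a Lipschitz function are Calderón–Zygmund operators [CM]. Such operators are bounded for $A_2$ weights [CF], and $|x|^{\pm1}\in A_2(\mathbb R^6)$.

**(F3)** The operator $|x|^{-1/2}|p|^{-1/2}$ is bounded (Kato's inequality). If $q$ is supported in $|x|\le1$ and has $P$-support in $|P|\le9$, then $\|q\|_{-1/2}\asymp\||p|^{-1/2}q\|$.

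The partial dilation generators
$$\Lambda_1=\tfrac12(x\cdot p+p\cdot x),\qquad \Lambda_0=-\tfrac12(X\cdot P+P\cdot X)$$
commute. Since $(i\Lambda_1-1)|x|^{-1/2}q=|x|^{-1/2}x\cdot\nabla_xq$, we have
$$|\langle Vu,q\rangle|\le g^{1/2}\,\|\langle\Lambda_1\rangle^{-1}V^{1/2}u\|\;\||x|^{1/2}\nabla_xq\|.\tag{2.2}$$

**Lemma 4.** *For $0<g\le1$, the operator $h$ is essentially self-adjoint on $C_c^\infty(\mathbb R^3\setminus0;\mathbb C^{16})$.*

*Proof.* Let $u\in L^2$ solve $hu=\pm iu$ weakly. By density and Hardy's inequality, the equation may be tested against $H^1(\mathbb R^3)$.

In a chiral basis, $h_0$ is the direct sum of the operators $\pm(\sigma_1\pm\sigma_2)\cdot p$. In each block write $u=(\phi,\mathbf A)$ in singlet and triplet components. Put $r=|x|$ and $n=(\pm i-g/r)/2$. Up to the sign of $n$, the equation is one of
$$\text{(i)}\quad p\phi=n\mathbf A,\ \ p\cdot\mathbf A=n\phi;\qquad\qquad\text{(ii)}\quad \phi=0,\ \ \operatorname{curl}\mathbf A=n\mathbf A .$$
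By rotation invariance it suffices to consider one partial wave, with spherical harmonic $Y_l$.

In case (i), $\phi=t(r)Y_l$, where
$$t''+\Big(\frac2r-\frac{n'}n\Big)t'+\Big(n^2-\frac{l(l+1)}{r^2}\Big)t=0 .$$
The exponents at the regular singular point $r=0$ are $-1\pm\sqrt{1+l(l+1)-g^2/4}$. Square integrability selects the larger exponent $s>-\frac12$, and then $u=O(r^s)$.

In case (ii), write $r\mathbf A=aY_l\hat x+b\nabla_SY_l+t\,\hat x\times\nabla_SY_l$. For $l=0$ we get $\mathbf A=0$. For $l\ge1$ the equations are $na=-l(l+1)t/r$, $nb=-t'$ and $nt=b'-a/r$. Hence
$$t''-\frac{n'}nt'+\Big(n^2-\frac{l(l+1)}{r^2}\Big)t=0,$$
with exponents $\pm\sqrt{l(l+1)-g^2/4}$. Square integrability selects the positive exponent $s>1$, and then $u=O(r^{s-1})$.

In both cases $Vu\in L^2$. So $u$ lies in the maximal domain of the self-adjoint Fourier multiplier $h_0$. Thus $\langle u,hu\rangle$ is real, and $u=0$. ∎

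## 3. A resolvent estimate at unit total momentum

Fix a unit vector $\mathbf e$ and let
$$\Gamma=\{P:\ \tfrac13<|P|<3,\ \ P\cdot\mathbf e>\tfrac34|P|\}.$$
Let $\mathscr D$ be the span of the products $\phi_1(X)\phi_2(x)$ with $\hat\phi_1\in C_c^\infty(\Gamma)$ and $\phi_2\in C_c^\infty(\mathbb R^3\setminus0;\mathbb C^{16})$. Put
$$U=-\nu\big(\langle x_1\rangle^{-1}+\langle x_2\rangle^{-1}\big),\qquad \omega=\big(\langle x_1\rangle^{-2}+\langle x_2\rangle^{-2}+|\epsilon|\big)^{1/2}.$$

**Proposition 5.** *There is a universal $\delta>0$ such that, for $0<g\le\delta$, $|\nu|\le\delta$, real $\epsilon$ with $0<|\epsilon|\le1$, and $w\in\mathscr D$,*
$$\|\omega w\|\le\delta^{-2}\,\|\omega^{-1}(H_0+V+U-i\epsilon)w\| .$$

*Proof.* Suppose the estimate fails for some small $\delta$, and normalize $\|\omega w\|=1$. Taking the imaginary part of $\langle w,(H_0+V+U-i\epsilon)w\rangle$ gives $|\epsilon|\|w\|^2\le\delta^2$. Therefore
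$$(H_0+V+U)w=f,\qquad \|\omega^{-1}f\|\le2\delta .\tag{3.1}$$
We will prove
$$\|\langle x_j\rangle^{-1}w\|^2\le C\delta\qquad(j=1,2).\tag{3.2}$$
For small $\delta$ this contradicts $\|\omega w\|=1$.

Let $\rho\in(0,\frac1{20})$ be a radius to be fixed in Step 4. Constants $C$ are absolute, and constants $C_\rho$ depend only on $\rho$. Choose smooth cutoffs in $x$ as follows:

- $\chi=1$ on $|x|\le\rho/2$, and $\chi=0$ on $|x|\ge\rho$.
- $\chi_\infty=0$ on $|x|\le\rho/20$, and $\chi_\infty=1$ on $|x|\ge\rho/10$.

Put
$$\mathcal M=\|\langle x\rangle^{-1}\chi_\infty w\|_{-1/2}^2+\|\langle x\rangle^{-1}w\|_{-2}^2,\qquad \mathcal E=\|Vw\|_{-1}^2,\qquad \mathcal S=\delta+\mathcal M .$$

### Step 1. Relative motion

We show that, for $\delta$ small depending on $\rho$,
$$\mathcal M\le C_\rho(\delta+\mathcal E).\tag{3.3}$$
Let $\rho_0=\rho/100$ and $\gamma(t)=e^{-1/t}1_{t>0}$. We use the three pairs $(G,\phi)$ given by
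$$G=\langle\xi\rangle^{-2},\quad \phi=2+\arctan(x\cdot\mathbf e),$$
and
$$G=\langle\xi\rangle^{-1/2},\quad \phi=\phi_\pm=\gamma(\pm x\cdot\mathbf e+\tfrac12|x|-\rho_0).$$
The functions $\phi_\pm$ vanish for $|x|\le2\rho_0/3$, and $\phi_++\phi_-$ has a positive lower bound on $|x|\ge4\rho_0$. In each case $F=\phi^2$ satisfies, with a fixed sign,
$$\pm P\cdot\nabla F\ge C_\rho^{-1}\big(|\nabla F|+\langle x\rangle^{-2}F\big)\qquad(P\in\Gamma).$$
Put $\tilde w=Gw$. Since $i[Q,F]=2P\cdot\nabla F$, the Fourier transform in $X$ and (2.1) give
$$\mathcal G:=\int\big(|\nabla F|+\langle x\rangle^{-2}F\big)|\tilde w|^2\le C_\rho\,|\operatorname{Im}\langle DH_0\tilde w,F\tilde w\rangle|.$$
Split $V=V'+V''$ by a smooth cutoff, with $V'$ supported in $|x|\le\rho_0/2$ and $V''$ smooth. Then
$$H_0\tilde w=(Gf+[U,G]w)-(U+V'')\tilde w+[V'',G]w-GV'w .$$
We estimate the four contributions in order.

1. We have $GDFG\in\Psi^0$ and $[U,G]^*DFG\in\delta\Psi^{-1}(\omega^2)$. So the first contribution is at most $C_\rho\delta$.
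2. By (2.1), the second is bounded by the integral of $C_\rho\delta\,(|\nabla F|+\langle x\rangle^{-2}F+\omega^2)|\tilde w|^2$. This is at most $C_\rho\delta(\mathcal G+1)$.
3. Let $A=D[V'',G]G^{-1}\in g\Psi^0(\langle x\rangle^{-2})$. The third pairing is $\langle A\phi\tilde w+[\phi,A]Gw,\phi\tilde w\rangle$. It is bounded by $C_\rho g(\mathcal G+\|\langle x\rangle^{-1}w\|_{-1}\mathcal G^{1/2})$. Here $g\|\langle x\rangle^{-1}w\|_{-1}\le C\mathcal E^{1/2}$, because $|x|/\langle x\rangle$ is bounded and Lipschitz.
4. We have $\|\langle x\rangle\phi DGV'w\|\le C_\rho\mathcal E^{1/2}$. For the first pair this holds because $DG\in\Psi^{-1}$. For the other two it holds because the supports are separated. So the fourth contribution is at most $C_\rho(\mathcal E\mathcal G)^{1/2}$.

Hence $\mathcal G\le C_\rho(\delta+\mathcal E)$ for each pair. The first pair controls the second term of $\mathcal M$. By (F1), the first term of $\mathcal M$ is at most
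$$C_\rho\big(\|\langle x\rangle^{-1}1_{|x|\ge4\rho_0}\langle\xi\rangle^{-1/2}w\|^2+\|\langle x\rangle^{-1}w\|_{-2}^2\big).$$
This proves (3.3).

### Step 2. Equations near the electron–electron collision

Put $z=\chi w$, $j=[h_0,\chi]w$ and $U_0=-2\nu\langle X\rangle^{-1}$. On $|x|\le1$ we have $\omega^2\asymp\langle X\rangle^{-2}+|\epsilon|$ and $|U-U_0|\le C\delta\omega^2$. Write $O_*$ for any function supported in $|x|\le\rho$ with $\|\omega^{-1}O_*\|\le C\delta$. Then
$$K_0z=j+O_*,\qquad K_0=h+Y+U_0 .\tag{3.4}$$

For a fixed smooth $\eta(x)$ supported in $\rho/10\le|x|\le1$, equation (3.1) gives
$$\|\eta w\|_{-1/2}+\|\eta H_0w\|_{-1/2}+\|h_0\eta w\|_{-1/2}\le C_\rho\mathcal S^{1/2}.\tag{3.5}$$
Now $Dj=[Q,\chi]w-[D,\chi]H_0w$ and $[Q,\chi]=-2i\nabla\chi\cdot P$. Consequently
$$\|j\|_{-1/2}+\|Dj\|_{-1/2}\le C_\rho\mathcal S^{1/2}.\tag{3.6}$$

Fix $\kappa\in\{0,1\}$ and $\lambda\in\mathbb R$, and let $\tau_\theta=e^{i\theta(\Lambda_\kappa-\lambda)}$ for real $\theta$. All estimates below are uniform in $\lambda$. Given $T=\int t(\theta)\tau_\theta\,d\theta$, write $T_s=\int e^{s\theta}t(\theta)\tau_\theta\,d\theta$. Suppose that $A$ is homogeneous of degree $a$ in $p$ (equivalently $-a$ in $x$) and of degree $a'$ in $P$ (equivalently $-a'$ in $X$). Then
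$$AT_s=T_{s+a\kappa+a'(\kappa-1)}A.\tag{3.7}$$
The potential $U_0$ obeys this rule up to a short-range error:
$$U_0\tau_\theta-e^{(\kappa-1)\theta}\tau_\theta U_0=\theta E_\theta\tau_\theta,\qquad |E_\theta|\le2\delta e^{|\theta|}\langle X\rangle^{-2}.\tag{3.8}$$
Indeed, $E_\theta=0$ for $\kappa=1$. For $\kappa=0$ one differentiates $(e^{2\theta}+|X|^2)^{-1/2}$ in $\theta$.

Let $M=\int_0^\infty \mathsf m(\theta)\tau_\theta\,d\theta$, where $\mathsf m\ge0$ and $\int e^{4\theta}\mathsf m\le2$. Put $v_s=M_sz$ and $v=v_0$, so that $\|\omega v\|\le C$. Apply $M_\kappa$, and then $M_{2\kappa-1}D$, to (3.4). Using (3.7) and (3.8) we obtain, respectively,
$$h_0v=-Vv-(Y+U_0)v_1+M_\kappa j+O_*,\tag{3.9}$$
$$\begin{aligned}Qv={}&-DU_0v-D'Vv_{-1}-D''Vv+D''U_0(v-v_1)\\&+M_{2\kappa-1}Dj+D'O_*+D''O_* .\end{aligned}\tag{3.10}$$

### Step 3. Using the sign of the repulsion

Take $\mathsf m=e^{-5\theta}1_{[0,1]}$. Explicit integration shows that $M_s$ is a function of $\Lambda_\kappa$ with modulus comparable to $\langle\Lambda_\kappa-\lambda\rangle^{-1}$, for $|s|\le3$. By (3.7) and (F3), for $|s|\le1$,
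$$\begin{aligned}\|V^{1/2}v_s\|^2&\asymp\mathcal C:=\|\langle\Lambda_\kappa-\lambda\rangle^{-1}V^{1/2}z\|^2,\\ \|v_s\|_{-1/2}^2&\asymp\mathcal D:=\|\langle\Lambda_\kappa-\lambda\rangle^{-1}|p|^{-1/2}z\|^2.\end{aligned}$$
We prove three inequalities:
$$|\langle v,hv\rangle|\le C_\rho\mathcal S,\tag{3.11}$$
$$|\langle v,h_0v\rangle|\le C(\mathcal D+\delta\mathcal C)+C_\rho\mathcal S,\tag{3.12}$$
$$\mathcal D\le C(\rho+\delta)\mathcal C+C_\rho\mathcal S.\tag{3.13}$$

*Proof of (3.11).* We have
$$\langle v,hv\rangle=\int k(\theta)\langle z,h\tau_\theta z\rangle\,d\theta,\qquad k(\theta)=\int e^{\kappa\theta'}\mathsf m(\theta')\mathsf m(\theta+\theta')\,d\theta'.$$
The function $k$ is Lipschitz and supported in $[-1,1]$. By scaling and (3.8),
$$(1-e^{-\theta})h\tau_\theta=K_0\tau_\theta-e^{(\kappa-1)\theta}\tau_\theta K_0-\theta E_\theta\tau_\theta .$$
Integrate this against the principal value of $k(\theta)/(1-e^{-\theta})$. It follows that $|\langle v,hv\rangle|$ is bounded by $C\delta$ plus two terms of the form $|\langle K_0z,Tz\rangle|$.

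In each of these, the density of $T$ is supported in $[-1,1]$, where it is a multiple of $\mathrm{p.v.}\,\theta^{-1}$ plus a bounded function. The same is true of $T_s$ and $T_s^*$ for each fixed $s$. Such densities have bounded Fourier transforms, so all these operators are bounded on $L^2$. By (3.7), $T$ and $T^*$ are also bounded for the norms $\||p|^{-1/2}\cdot\|$ and $\|\langle X\rangle\cdot\|$. By duality they are bounded for $\|\langle X\rangle^{-1}\cdot\|$. Thus $\|\omega Tz\|\le C$, and the term $O_*$ in (3.4) contributes at most $C\delta$.

It remains to bound $\langle j,Tz\rangle$. Choose $\eta$ equal to $1$ on $\rho/6\le|x|\le3\rho$ and supported in $\rho/10\le|x|\le4\rho$. Since $T$ dilates by a factor of at most $e$,
$$\langle j,Tz\rangle=\langle[h_0,\chi]y_1,y_2\rangle,\qquad y_1=\eta w,\quad y_2=T\eta z .$$
By (3.5), (3.7) and (F3),
$$\|y_i\|_{-1/2}+\|h_0y_i\|_{-1/2}\le C_\rho\mathcal S^{1/2}.$$

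We now use a div–curl argument, based on the kernel splitting that also appears in [DO]. Let $y_i'$ be the component of $1_{|p|\ge1}y_i$ in $\ker h_0(p)$, and put $y_i''=y_i-y_i'$. The nonzero eigenvalues of $h_0(p)$ are $\pm2|p|$, so $\|y_i''\|_{1/2}\le C_\rho\mathcal S^{1/2}$. Also $\langle[h_0,\chi]y_1',y_2'\rangle=0$, because $h_0y_i'=0$. The commutator $[h_0,\chi]$ is a smooth matrix function, so the remaining terms are bounded by $C_\rho\mathcal S$. This proves (3.11).

*Proof of (3.12).* The eigenvalues of $h_0(p)$ give $|\langle v,h_0v\rangle|\le\frac12\||p|^{-1/2}h_0v\|^2$. Insert (3.9), and use (3.6) together with Kato's inequality in the form $\||p|^{-1/2}Vv\|^2\le Cg\,\mathcal C$.

*Proof of (3.13).* Fix a real $F\in C_c^\infty(\mathbb R^3)$, independent of $\rho$, with $F(x)=x\cdot\mathbf e$ on $|x|\le1$. Put $b=\frac12(F\langle\xi\rangle^{-1}+\langle\xi\rangle^{-1}F)$. On the $P$-support of $v$ we have $P\cdot\mathbf e\ge\frac1{12}$, so
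$$\langle v,i[Q,b]v\rangle=2\langle v,P\cdot\mathbf e\,\langle\xi\rangle^{-1}v\rangle\ge C^{-1}\mathcal D .$$
We estimate the left side by (2.1) and (3.10).

- The two terms containing $U_0$ contribute at most $C\delta\mathcal D$. For the first we use $U_0[D,b]+[U_0,bD]\in\delta\Psi^{-1}$. For the second we use that $D''$ involves only $P$.
- The last three terms contribute at most $C_\rho(\mathcal S\mathcal D)^{1/2}+C\delta$.
- For $\hat D\in\{D',D''\}$ we have
$$\hat Db=\tfrac12(FA+AF)+\tfrac12[\hat D,F]\langle\xi\rangle^{-1},\qquad A=\hat D\langle\xi\rangle^{-1}\in\Psi^0.$$
Also $|F|\le\rho$ on the supports of the $v_s$. By (F2) and (F3), the terms containing $V$ contribute at most $C\rho\,\mathcal C+C(g\,\mathcal C\mathcal D)^{1/2}$.

Young's inequality gives (3.13).

### Step 4. Closing these estimates

Since $\|V^{1/2}v\|^2=\langle v,hv\rangle-\langle v,h_0v\rangle$, Step 3 gives
$$\mathcal C\le C(\rho+\delta)\mathcal C+C_\rho\mathcal S.$$
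Fix $\rho$ so that $C\rho\le\frac14$. From now on all constants are absolute. For small $\delta$ we obtain $\mathcal C+\mathcal D\le C\mathcal S$.

Take $\kappa=1$ and $\lambda=0$. Applying (2.2) to test functions cut off to $|x|\le1$ gives $\|Vz\|_{-1}^2\le Cg\mathcal S$. Also $\|V(1-\chi)w\|_{-1}^2\le Cg^2\mathcal M$. Hence $\mathcal E\le C\delta\mathcal S$. Together with (3.3), this yields, for both values of $\kappa$ and every $\lambda$,
$$\mathcal M+\mathcal E+\mathcal C+\mathcal D\le C\delta .\tag{3.14}$$

### Step 5. Motion past the nucleus for separated electrons

On $\mathbb R^3$ let $\mathsf a(y)=\langle y\rangle-c_0\langle y\rangle^{3/4}$. For a small fixed $c_0>0$,
$$\nabla^2\mathsf a\ge C^{-1}\langle y\rangle^{-5/4},\qquad \Delta^2\mathsf a\le0 .$$
On compact sets this follows from $\nabla^2\langle y\rangle>0$ and $\Delta^2\langle y\rangle=-15\langle y\rangle^{-7}$. At infinity the tangential Hessian is of order $|y|^{-1}$, while $(r^{3/4})''<0$ and $\Delta^2r^{3/4}>0$.

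For the rest of the proof put
$$b=\tfrac12\langle\xi\rangle^{-1}\big(\nabla\mathsf a(x_1)\cdot p_1+p_1\cdot\nabla\mathsf a(x_1)\big)\langle\xi\rangle^{-1}\in\Psi^{-1}.$$
Then $[D,b]\in\Psi^{-1}(\langle x_1\rangle^{-1})$. The Morawetz identity
$$i[Q,b]=\langle\xi\rangle^{-1}\big(2p_1\cdot\nabla^2\mathsf a\,p_1-\tfrac12\Delta^2\mathsf a\big)\langle\xi\rangle^{-1}$$
gives
$$\mathcal N(u):=\|\langle x_1\rangle^{-5/8}p_1\langle\xi\rangle^{-1}u\|^2\le C\,|\operatorname{Im}\langle Qu,bu\rangle|.\tag{3.15}$$

For $u=(1-\chi)w$ we have $Qu=D\big((1-\chi)f-j-(V''+U)u\big)$. For $\phi=V''+U$, the operator $\phi[D,b]+[\phi,bD]$ lies in $\delta\Psi^{-1}(\omega^2+\langle x\rangle^{-2})$. Thus (2.1), (3.6) and (3.14) give
$$\mathcal N((1-\chi)w)\le C\delta .\tag{3.16}$$

### Step 6. Motion past the nucleus for a close pair

In Step 2 take $\kappa=\lambda=0$ and $\mathsf m=Le^{-L\theta}$ with $L\ge8$. Then $M_s=L(L-s-i\Lambda_0)^{-1}$, and for $|s|\le1$,
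$$|M_s|+L|M_s-M_0|\le C\langle\Lambda_0/L\rangle^{-1}.$$
Summing (3.14) over unit spectral intervals of $\Lambda_0$ gives
$$\|V^{1/2}v\|^2+\|v\|_{-1/2}^2\le CL\delta,$$
$$\|V^{1/2}(v-v_s)\|^2+\|v-v_s\|_{-1/2}^2\le C\delta/L .$$
The contraction $M$ commutes with $\Lambda_1$, $V$ and $p$, so we also have
$$\|\langle\Lambda_1\rangle^{-1}V^{1/2}v\|^2+\|v\|_{-2}^2\le C\delta .$$

Insert (3.10) into (3.15), writing its terms containing $V$ as $-DVv+D'V(v-v_{-1})$.

- The terms $DU_0v$, $D'O_*$ and $D''O_*$ contribute at most $C\delta$, as in Step 5.
- The terms containing $v-v_{\pm1}$ contribute at most $C(\delta/L)^{1/2}(L\delta)^{1/2}=C\delta$, by (F1) and (F2).
- The term containing $Dj$ contributes at most $CL^{1/2}\delta$.
- For the remaining term, (2.1) gives $2i\operatorname{Im}\langle DVv,bv\rangle=\langle Vv,q\rangle$, where
$$q=[D,b]v+[bD,|x|]\,|x|^{-1}v .$$
By (F2), $\||x|^{1/2}\nabla_xq\|\le Cg^{-1/2}\|V^{1/2}v\|$. By (2.2), this term contributes at most $CL^{1/2}\delta$.

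Thus $\mathcal N(v)\le CL^{1/2}\delta$. The identity $\langle\xi\rangle^2=1+P^2-2p_2\cdot p_1$ and the bounded $P$-support now give
$$\|\langle X\rangle^{-5/8}v\|^2+\|\langle X\rangle^{-5/8}Pv\|^2\le C\big(\mathcal N(v)+\|v\|_{-2}^2\big)\le CL^{1/2}\delta .$$
Since $z=(1-i\Lambda_0/L)v$, we have $|z|\le C(|v|+|Pv|)$ on $|X|\le L$. Hence $\|1_{|X|\le L}z\|^2\le CL^{7/4}\delta$. Multiplying by $L^{-2}$ and summing over dyadic $L$ yields
$$\|\langle X\rangle^{-1}z\|^2\le C\delta .\tag{3.17}$$

### Step 7. Conclusion

By (3.16) and (3.17), $\|\langle x_1\rangle^{-1}p_1\langle\xi\rangle^{-1}w\|^2\le C\delta$. The symbol $p_1^2\langle\xi\rangle^{-2}+Q^2\langle\xi\rangle^{-4}$ is elliptic of order zero away from $\xi=0$, and $\hat w$ vanishes near $\xi=0$. Therefore
$$\|\langle x_1\rangle^{-1}w\|^2\le C\|\langle x_1\rangle^{-1}p_1\langle\xi\rangle^{-1}w\|^2+C\|H_0w\|_{-1}^2\le C\delta,$$
by (3.1) and (3.14). Exchanging the electrons gives the bound for $x_2$. This proves (3.2) and the proposition. ∎

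## 4. Proof of Theorem 1

Let $u\in L^2$ solve $(K-i\epsilon)u=0$ weakly, for some real $\epsilon\ne0$. By Hardy's inequality the equation may be tested against $H^1$.

Take a dyadic partition of unity $\sum_{n\in\mathbb Z}\varphi_0(2^{-n}P)=1$, with $0\le\varphi_0\le1$ supported in $\frac12\le|P|\le2$. Put
$$u_n=\varphi_0(2^{-n}P)u,\qquad d_n=\sum_j\|\langle2^nx_j\rangle^{-1}u_n\|,\qquad d=\sup_nd_n\le2\|u\| .$$
We will prove that, for $g,|\nu|\le\delta$,
$$d_0\le C|\nu|\,d,\tag{4.1}$$
with $C$ independent of $\epsilon$. A dyadic dilation of $u$ changes $\epsilon$ and shifts the sequence $(d_n)$. So (4.1) implies $d\le C|\nu|d$. For small $\nu$ this forces $u=0$, which proves the theorem.

Write $\varphi_0$ as a finite sum of functions $\varphi$, each compactly supported in a set $\Gamma$ as in Section 3. For $w=\varphi(P)u$ we have, weakly,
$$(H_0+V+U-i\epsilon)w=\nu\sum_jA_ju,\qquad A_j=\varphi(P)|x_j|^{-1}-\langle x_j\rangle^{-1}\varphi(P).\tag{4.2}$$
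The $A_j$ are bounded by Hardy's inequality. We claim that
$$\|\langle x_j\rangle A_ju_n\|\le C2^{-|n|/2}d_n .\tag{4.3}$$

Use the coordinates $(y,x)$ with $y=x_j$. Then $P=-i\nabla_y$, and we may regard all functions as functions of $y$ with values in $L^2_x$. The operator $\langle y\rangle\varphi(P)\langle y\rangle^{-1}$ maps both $L^1$ and $L^2$ to $L^2$. Let $\Theta$ be a Schwartz function whose Fourier transform agrees with that of $|y|^{-1}$ on $\frac15\le|P|\le5$.

*Case $|n|\le4$.* The operator $\langle y\rangle[\varphi(P),\langle y\rangle^{-1}]\langle y\rangle=[\langle y\rangle,\varphi(P)]$ is bounded by Schur's test. Also $\langle y\rangle^2(|y|^{-1}-\langle y\rangle^{-1})\in L^2+L^\infty$. So $\langle y\rangle A_j\langle y\rangle$ is bounded.

*Case $n\ge5$.* Comparing Fourier supports gives $A_ju_n=\varphi(P)\,2^n\Theta(2^ny)u_n$. By Cauchy–Schwarz,
$$\|\langle y\rangle2^n\Theta(2^ny)u_n\|_{L^1}\le C2^{-n/2}d_n.$$

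*Case $n\le-5$.* Now $A_ju_n=\varphi(P)\Theta u_n$. The function $u_n$ is reproduced by convolution with a Schwartz function at scale $2^{-n}$. Hence $|u_n(y)|\le C2^{3n/2}\langle y\rangle d_n$, which suffices.

This proves (4.3). Summing over $n$ gives $\|\langle x_j\rangle A_ju\|\le Cd$.

By Lemma 4, $h$ is essentially self-adjoint on $\mathscr D$ in the space of $L^2$ functions with $P$-support in $\Gamma$. The operators $Y$, $U$ and $\omega^{\pm1}$ are bounded from this space to $L^2$. By (4.2), $w$ is therefore a limit of elements of $\mathscr D$ in the graph norm.

If $|\epsilon|\le1$, Proposition 5 and the inequality $\omega^{-1}\le\langle x_j\rangle$ give $\|\omega w\|\le C|\nu|d$. If $|\epsilon|>1$, symmetry directly gives $\|w\|\le C|\nu|d$. Summing over $\varphi$ proves (4.1).

The statement about $H_c$ follows with $g=1/c$ and $\nu=Z/c$, since the mass term is bounded. ∎

## 5. Proof of Theorem 2

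We now work with antisymmetric functions. Let $\mathsf N=1-\frac12(\beta_1+\beta_2)$, with eigenprojections $\Pi_0,\Pi_1,\Pi_2$. The operator $H_0$ changes $\mathsf N$ by $\pm1$.

By Theorem 1, the closure $K_c$ of $cH_0+W$ is self-adjoint for large $c$. It is homogeneous of degree $-1$, because its core is dilation invariant. The dilates of $H_c$ therefore form the analytic family
$$H_c(\theta)=e^{-\theta}K_c-2c^2\mathsf N$$
on the fixed domain $D(K_c)\supset H^1$.

For $H_\infty(\theta)=\frac12e^{-2\theta}(p_1^2+p_2^2)+e^{-\theta}W$ we use the Balslev–Combes theorem ([BC]; [RS, §XIII.10]) in the following form.

- For $\psi\in\mathcal V$, the map $\theta\mapsto\psi_\theta\in H^2$ is analytic on $|\operatorname{Im}\theta|<\pi/2$.
- For such $\theta$, the number $E$ is an isolated semisimple eigenvalue of $H_\infty(\theta)$, with eigenspace $\{\psi_\theta:\psi\in\mathcal V\}$.
- For $0<\operatorname{Im}\theta<\pi/2$, the spectrum of $H_\infty(\theta)$ lies in the closed lower half-plane.

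From now on $\theta=\pm i\pi/6$. Choose $r$ so that $E$ is the only spectral point of $H_\infty(\theta)$ in $|\zeta-E|\le r$.

**Norm resolvent convergence.** Put $J=(1+2c^2\mathsf N)^{1/2}$ and $R(\zeta)=(H_c(\theta)-\zeta)^{-1}$. The operator $e^\theta(H_c(\theta)-1)=K_c-e^\theta J^2$ has imaginary part $\mp\frac12J^2$. It is therefore invertible, and
$$\|JR(1)J\|\le2 .\tag{5.1}$$
For $\phi=\Pi_0\phi\in H^2$, put $\Phi=\phi+\frac{e^{-\theta}}{2c}H_0\phi\in H^1$. A direct computation gives
$$(H_c(\theta)-\zeta)\Phi=(H_\infty(\theta)-\zeta)\phi+\frac{e^{-\theta}}{2c}(e^{-\theta}W-\zeta)H_0\phi+q,\tag{5.2}$$
where $q=e^{-2\theta}(\alpha_1\cdot p_1)(\alpha_2\cdot p_2)\phi$. The three terms lie in the ranges of $\Pi_0$, $\Pi_1$ and $\Pi_2$ respectively. By (5.1), (5.2) and Hardy's inequality,
$$\|R(1)-(H_\infty(\theta)-1)^{-1}\Pi_0\|=O(1/c).$$

It follows that $R(\zeta)$ converges in norm on compact subsets of the resolvent set of $H_\infty(\theta)$. In particular, the Riesz projection $\mathsf P_c$ for the disc converges in norm and has rank $m$ for large $c$. Applying the resolvent identity twice and using (5.1), we also get
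$$\|JR(\zeta)J\|\le C\qquad(|\zeta-E|=r).\tag{5.3}$$

**Meromorphic continuation.** Let $\operatorname{Re}\zeta>0$ and $\operatorname{Im}\zeta>0$. For $0\le\operatorname{Im}\theta'\le\pi/6$, the operator $e^{\theta'}(H_c(\theta')-\zeta)$ has strictly negative imaginary part, so it is invertible. For analytic $f,f'$, continuation from real $\theta'$ gives
$$\langle f',(H_c-\zeta)^{-1}f\rangle=\langle f'_{\bar\theta},R(\zeta)f_\theta\rangle,\qquad\theta=i\pi/6 .\tag{5.4}$$
For large $c$, this identity continues along a fixed path in the upper half-plane to the upper half of the disc. Its right side is meromorphic in the whole disc. The vectors $f_\theta$ are dense, so the poles are exactly the eigenvalues of $H_c(\theta)$, and none has $\operatorname{Im}\zeta>0$. For $\theta=-i\pi/6$, (5.4) holds in the lower half of the disc.

**The expansion.** Given $\psi\in\mathcal V$, take $\phi=\psi_\theta$ in (5.2) and set
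$$\Psi=\Phi+\frac{q_c}{4c^2},\qquad q_c=1_{|\xi|\le\sqrt c}\,q,\qquad \varrho=(H_c(\theta)-E)\Psi .$$
Since $q_c\to q$ and $\|q_c\|_1=O(\sqrt c)$, we have $(H_c(\theta)-E)q_c/(4c^2)\to-q$. Thus $\|\varrho\|=o(1)$. Also $\Pi_0\varrho=0$, so $\|J^{-1}\varrho\|=o(1/c)$. From
$$(1-\mathsf P_c)\Psi=\frac1{2\pi i}\oint\frac{R(\zeta)\varrho}{\zeta-E}\,d\zeta$$
and (5.3) we obtain
$$\|J(1-\mathsf P_c)\Psi\|=o(1/c).\tag{5.5}$$

Let primes denote the same construction for $\psi'\in\mathcal V$ and $\bar\theta$. We have $H_c(\theta)^*=H_c(\bar\theta)$, so (5.5) and (5.2) give
$$\begin{aligned}\langle\Psi',(H_c(\theta)-E)\mathsf P_c\Psi\rangle&=\langle\Psi',\varrho\rangle+o(c^{-2})=\langle\Phi',\varrho\rangle+o(c^{-2})\\&=\frac{e^{-2\theta}\langle H_0\psi'_{\bar\theta},(e^{-\theta}W-E)H_0\psi_\theta\rangle+\langle q',q\rangle}{4c^2}+o(c^{-2}).\end{aligned}$$
The numerator is analytic in $\theta$ and constant for real $\theta$. Evaluating it at $\theta=0$ gives $4\langle\psi',B\psi\rangle$. Moreover $\langle\Psi',\mathsf P_c\Psi\rangle\to\langle\psi',\psi\rangle$.

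Identify $\mathcal V$ with $\operatorname{ran}\mathsf P_c$ through $\psi\mapsto\mathsf P_c\Psi$. We have shown that the restriction of $c^2(H_c(\theta)-E)$ to this space converges to $B$. This proves the expansion of $\zeta_k(c)$.

**The dynamics.** By the maximum principle, $R(\zeta)(1-\mathsf P_c)$ is uniformly bounded in the disc. Taking $\zeta=E+c^{-2}\lambda$ with $\operatorname{Im}\lambda>0$ in (5.4) gives
$$\langle\psi',(c^2(H_c-E)-\lambda)^{-1}\psi\rangle\to\langle\psi',(B-\lambda)^{-1}\psi\rangle .$$
The corresponding spectral measures therefore converge weakly, and so do their Fourier transforms. Hence the projection of $e^{-ic^2t(H_c-E)}\psi$ onto $\mathcal V$ tends to $e^{-itB}\psi$. Both evolutions preserve the norm, so the full vector converges. ∎

## 6. Proof of Theorem 3

It suffices to exclude real resonances. The resolvent matrix elements of a dense set of vectors are then locally bounded up to the interval $(E-r,E+r)$, which implies absolute continuity there.

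Suppose that a real resonance $\zeta=\zeta(c)$ exists along a sequence $c\to\infty$. By (5.4) and self-adjointness, the pole is simple and $\zeta$ is an eigenvalue of $H_c$. Take residues in (5.4) for both signs of $\theta$. This yields an eigenvector $u$ of $H_c$ and eigenvectors $u^\theta$ of $H_c(\theta)$, for $\theta=\pm i\pi/6$, such that
$$\langle f,u\rangle=\langle f_{\bar\theta},u^\theta\rangle\qquad\text{for all analytic }f.\tag{6.1}$$

Normalize so that the norms of the two vectors $u^\theta$ sum to one. Each has the form $\mathsf P_c\Psi$, built from a bounded sequence in $\mathcal V$. Pass to a subsequence on which both sequences converge. By (6.1) the two limits agree, so $u^\theta\to\psi_\theta$ for a single nonzero $\psi\in\mathcal V$. By (5.5),
$$u^\theta=\Phi+\tilde u,\qquad \|\tilde u\|=o(c^{-1}),\qquad\|\Pi_1\tilde u\|=o(c^{-2}).\tag{6.2}$$
Here $\Pi_0\Phi\to\psi_\theta$ in $H^2$, $\|\Pi_1\Phi\|_1=O(1/c)$, and $\Pi_2\Phi=0$.

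**Two components of the equation.** Let $\mathsf e_0$ and $\mathsf e_2$ be the spin singlet placed in the upper–upper and the lower–lower components, respectively. Put $\mathsf e_\pm=\mathsf e_0\pm\mathsf e_2$. Since $\sigma_1=-\sigma_2$ on the singlet,
$$(\alpha_1-\alpha_2)\mathsf e_-=0,\qquad(\alpha_1+\alpha_2)\mathsf e_+=0,\qquad \mathsf N\mathsf e_-=\mathsf e_--\mathsf e_+ .$$
Write $(\cdot,\cdot)$ for the inner product of $\mathbb C^{16}$, and put $a=(\mathsf e_-,u^\theta)$ and $b=(\mathsf e_+,u^\theta)$. Let $W_{\rm n}$ be the nuclear part of $W$.

The $\mathsf e_-$ component of the eigenvalue equation contains no derivative in $x$:
$$\Big(1-\frac{e^{-\theta}}{2c^2|x|}\Big)a=b+\frac{e^{-\theta}}{2c}(\mathsf e_-,Y\Pi_1u^\theta)+\frac{e^{-\theta}W_{\rm n}-\zeta}{2c^2}\,a .\tag{6.3}$$

Next put $\tilde b=(\mathsf e_+,\tilde u)$. The Clifford relations give $(\alpha_{1,k}\mathsf e_+,h_0\tilde u)=2p_k\tilde b$, where $k$ labels Cartesian components. By (5.2), $\Pi_1(H_c(\theta)-\zeta)\tilde u=O(1/c)$ in $L^2$. Hence, with an error measured in $L^2$,
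$$2p_k\tilde b=-(\alpha_{1,k}\mathsf e_+,Y\tilde u)+\frac{e^\theta(2c^2+\zeta)-W}{c}(\alpha_{1,k}\mathsf e_+,\Pi_1\tilde u)+O(c^{-2}).\tag{6.4}$$

**The limit at the scale $|x|\sim c^{-2}$.** Let $\eta(X)$ be a Schwartz function. Let $k(s)$ be smooth on $(0,\infty)$ and vanish faster than any power at $0$ and at $\infty$. Define
$$[q](x)=\int\eta(X)q(X,x)\,dX,\qquad I(q)=c^6\int k(c^2|x|)\,[q](x)\,dx .$$
Each of $[q](x)$, $[Pq](x)$ and $[W_{\rm n}q](x)$ is bounded by $C\|q(\cdot,x)\|_{L^2_X}$. By Cauchy–Schwarz and Hardy's inequality,
$$|I(q)|+|I(Pq)|+|I(W_{\rm n}q)|\le C\min\big(c^3\|q\|,\ c\|q\|_1\big).$$
With (6.2), this shows that $I$ of each of the last two terms in (6.3) tends to zero.

By (6.2) and (6.4),
$$|\nabla[\tilde b](x)|\le\Big(1+\frac1{c^2|x|}\Big)\varepsilon_c(x),\qquad\|\varepsilon_c\|_{L^2(\mathbb R^3)}=o(1/c).$$
Write $k(|y|)=\operatorname{div}\mathbf F(y)$, where $\mathbf F(y)=y|y|^{-3}\int_0^{|y|}k(s)s^2\,ds$. Then $(1+|y|^{-1})\mathbf F\in L^2$. Integration by parts gives
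$$|I(\tilde b)|=\Big|\int c^4\mathbf F(c^2x)\cdot\nabla[\tilde b]\,dx\Big|\le Cc\,\|\varepsilon_c\|_{L^2}\to0 .$$
Finally, $[b-\tilde b]\to[(\mathsf e_0,\psi_\theta)]$ in $H^2(\mathbb R^3)$, hence uniformly.

Because $e^{-\theta}$ is not real, we may apply these conclusions with $k(s)/(1-e^{-\theta}/(2s))$ in place of $k$. Equation (6.3) then gives
$$I(a)\to\int\eta(X)\,(\mathsf e_0,\psi_\theta(X,0))\,dX\ \int_0^\infty\frac{4\pi s^2k(s)}{1-e^{-\theta}/(2s)}\,ds .\tag{6.5}$$

**The contradiction.** Take $k(s)=e^{-(\log s)^2}$, and let $\eta$ be a real polynomial times $e^{-|X|^2}$. The antisymmetric vector $f=c^6\eta(X)k(c^2|x|)\mathsf e_-$ is analytic. Apply (6.1), and then (6.5) with the functions $\eta(e^\theta X)$ and $k(e^\theta s)$. We find
$$\lim\langle f,u\rangle=\mu\int_{e^\theta\mathbb R_+}\frac{4\pi s^3k(s)}{s-\frac12}\,ds,\qquad \mu=\int\eta(X)(\mathsf e_0,\psi(X,0))\,dX .$$
Here we used that $\int\eta(e^\theta X)\psi_\theta(X,0)\,dX$ is analytic in $\theta$ and constant for real $\theta$.

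The left side is the same for $\theta=i\pi/6$ and $\theta=-i\pi/6$. The two ray integrals differ by the nonzero residue at $s=\frac12$. Therefore $\mu=0$ for every such $\eta$, and the singlet component of $\psi$ vanishes on $\{x_1=x_2\}$. The triplet components vanish there by antisymmetry. This contradicts the hypothesis. ∎
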